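\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\RapDec}{\mathrm{RapDec}}

\begin{document}
\title[Pinned Falconer problem]{An asymptotically sharp threshold for the pinned Falconer distance problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact set $E\subset\R^d$ of Hausdorff dimension greater than $\frac d2+C\frac{\log d}{d}$ contains a point whose pinned distance set has positive Lebesgue measure. The conjectured threshold is $\frac d2$, and the previous one, due to Du--Ou--Ren--Zhang, was $\frac d2+\frac14-\frac1{8d+4}$. We also lower their threshold explicitly in every dimension $d\ge3$, and we show that sets of dimension $\frac d2$ have pinned distance sets of dimension at least $1-C\frac{\log d}d$.
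\end{abstract}
\maketitle

\section{Introduction}

Falconer \cite{Fa} conjectured that a compact set $E\subset\R^d$, $d\ge2$, with $\dim_H(E)>\frac d2$ determines a set of distances of positive measure. This was recently proved by OpenAI \cite{OAI}; see also \cite{ILLLR,BIY}. The proof averages over both endpoints of a distance. It leaves open the corresponding question for the \emph{pinned distance sets}
\[
\Delta_y(E):=\{|x-y|:x\in E\}.
\]

\begin{conjecture*}
If $d\ge2$ and $E\subset\R^d$ is compact with $\dim_H(E)>\frac d2$, then $|\Delta_y(E)|>0$ for some $y\in E$.
\end{conjecture*}

Our main result establishes this up to an error that tends to zero with the dimension.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that for all $d\ge3$ and all compact $E\subset\R^d$,
\[
\dim_H(E)>\frac d2+C\,\frac{\log d}d\quad\Longrightarrow\quad|\Delta_y(E)|>0\ \text{ for some }y\in E.
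\]
\end{theorem}

The first pinned threshold, $\frac{d+1}2$, is due to Peres and Schlag \cite{PS}. After Liu \cite{Liu19} brought restriction theory to bear on the problem, the records became
\[
\begin{cases}
\frac54,&d=2\quad\text{(Guth--Iosevich--Ou--Wang \cite{GIOW})},\\
\frac d2+\frac14-\frac1{8d+4},&d\ge3\quad\text{(Du--Ou--Ren--Zhang \cite{DORZ})}.
\end{cases}
\]
For $d=3,4,5,\dots$ the excess over $\frac d2$ is $0.214\ldots$, $0.222\ldots$, $0.227\ldots$, increasing to $\frac14$. Theorem \ref{main} improves on this for large $d$. The next theorem does so for every $d\ge3$.

\begin{theorem}\label{explicit}
Let $c_3=\frac15$, and for $d\ge4$ let
\[
c_d=\tfrac{3-\sqrt7}2=0.177\ldots\ \ (d\text{ even}),\qquad c_d=\tfrac{5-\sqrt{17}}4=0.219\ldots\ \ (d\text{ odd}).
\]
If $d\ge3$ and $E\subset\R^d$ is compact with $\dim_H(E)>\frac d2+c_d$, then $|\Delta_y(E)|>0$ for some $y\in E$.
\end{theorem}

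Below the threshold we obtain a dimension estimate.

\begin{theorem}\label{dimension}
There is an absolute constant $C$ such that for all $d\ge3$ and all nonempty compact $E\subset\R^d$,
\[
\sup_{y\in E}\dim_H(\Delta_y(E))\ge\min\Big(1,\ 2\dim_H(E)-d+1-C\,\frac{\log d}d\Big).
\]
\end{theorem}

For $\dim_H(E)=\frac d2$ this bound tends to $1$, whereas the bound $\frac{d+2}{2(d+1)}$ of \cite{DORZ} tends to $\frac12$. When $\dim_H(E)>\frac d2$, Cs\"ornyei and Stull \cite{CS} obtained $\frac23$ for $d=3,4$, and Shmerkin and Wang \cite{SW} obtained $1$ for sets of equal Hausdorff and packing dimension.

We do not prove the conjecture in any fixed dimension, and we have no new result in the plane.

\subsection*{Old and new ideas}
We use $L^2$ orthogonality at many scales in place of decoupling, as Liu \cite{Liu26} and Gan--Liu--Wu \cite{GLW} did in the plane. The scales are chosen according to the branching of the pins, following Keleti--Shmerkin \cite{KS}. Passing from one scale to the next costs the number of boxes of pins met by a typical tube. Kaufman's argument \cite{Ka} and Ren's radial projection theorem \cite{Ren} bound this number by a quantity $K$ that measures excess branching; such a bound is also used in the unpinned problem \cite{ILLLR}. We add three things.

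First, if the directions of the tubes avoid subspaces, then $K$ improves to $K^{1/j}$, where $j$ can be comparable to $d$. Indeed, walking along rich tubes in $j$ directions, as in Christ's method of refinements \cite{Ch}, produces a very rich $j$-plane. This contradicts a thin planes estimate that comes from iterating Ren's theorem. Thin planes were derived from that theorem earlier by Bright--Ortiz--Zakharov \cite{BOZ}, in a different form.

Second, once the excess branching exceeds a power of the frequency that is bounded independently of $d$, the curvature of spheres lets us skip scales at no cost. Together with the first point, this makes each step cost $O(1/d)$ in the exponent.

Third, a $\frac d2$-dimensional measure need not avoid subspaces; this obstruction is discussed in \cite{SW,DORZ}. We pass to a counterexample whose convex hull is as small as possible, and adapt all boxes to its John ellipsoid. This is in the spirit of two-ends reductions and of the use of convex sets in \cite{WZ}. At coarse scales the rescaled directions then avoid subspaces. At fine scales a third of the coordinates play no role, and in the remaining ones the Frostman condition suffices.

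\subsection*{Outline of the paper}
Section \ref{s2} reduces the theorems to two estimates. Section \ref{s3} bounds the number of points in a typical tube, and Section \ref{s4} sets up the multiscale $L^2$ argument. The two estimates are proved in Sections \ref{s5} and \ref{s6}.

\subsection*{Notations}
The frequency $R$ tends to infinity through a set of powers of $2$, and sets and measures may depend on it. Implicit constants may depend on $d$, on fixed exponents and on Frostman constants. The constant in an exponent $O(\eta)$ does not depend on $\eta$. We write $A\lessapprox B$ for $A\le R^{o(1)}B$. A quantity is \emph{negligible} if it is $O(R^{-\gamma})$ for some $\gamma>0$; otherwise it is $\gtrapprox1$ along a subsequence. It is $\RapDec(R)$ if it is $O(R^{-\gamma})$ for all $\gamma$. A negligible bound proved for every sequence of objects from a family is uniform over the family, since we may choose a nearly worst object for each $R$.

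An \emph{$s$-dimensional measure} is a probability measure with $\mu(B(x,r))\lesssim r^s$. We write $A^{(r)}$ for the $r$-neighborhood of $A$, and $A_z$ for the slice at $z$ of a set of pairs. An \emph{$(r,k)$-plate} is the $r$-neighborhood of an affine $k$-plane in $B(0,10)$, and an \emph{$r$-tube} is an $(r,1)$-plate.

\section{Main estimates}\label{s2}

In this section $\mu$ and $\nu$ are supported in the balls of radius $\frac1{1000d}$ about $0$ and $(0,\dots,0,1)$ respectively. If $\dim_H(E)>s>0$, then after a similarity $E$ supports two such $s$-dimensional measures.

Let $D^y(x)=|x-y|^2$. Let $P_R=P_{\le R}-P_{\le R/2}$ be the usual Littlewood--Paley projection on $\R$ to frequencies $R/2\le|\omega|\le2R$. For $0<\tau\le1$ put
\[
\|f\|_{(\tau)}=\inf\{\|f_1\|_{L^1}+R^{(\tau-1)/2}\|f_2\|_{L^2}:f=f_1+f_2\}.
\]

\begin{prop}\label{est1}
There are absolute constants $C_0,d_0$ with the following property. Let $d\ge d_0$ and $\frac{d-1}2<s\le\frac{d+1}2$, and let $\mu,\nu$ be $s$-dimensional. If $0<\tau\le1$ and $\tau<2s-d+1-C_0\frac{\log d}d$, then $\int\|P_RD^y_*\mu\|_{(\tau)}\,d\nu(y)$ is negligible.
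\end{prop}

\begin{prop}\label{est2}
Let $d\ge3$ and $t>s=\frac d2+c_d$, and let $\mu,\nu$ be $t$-dimensional. There is $\eps>0$ such that the following holds for large $R$. Let $\cG$ be a set of pairs $(x,y)$ such that $\mu(T\cap\cG_y)\le R^\eps\rho^s$ for every $y$, every $\rho\ge R^{-1}$ and every $\rho$-tube $T$ through $y$. Then there are functions $0\le\chi_y(x)\le1$ such that, for all measures $0\le\mu'\le\mu$,
\[
\iint_{\cG}(1-\chi_y)\,d\mu\,d\nu\le R^{-\eps},\qquad\int\|P_RD^y_*(\chi_y\mu')\|_{L^2}^2\,d\nu(y)\le R^{-\eps}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dimension} using Proposition \ref{est1}]
By \cite{PS} we may assume $\dim_H(E)\le\frac{d+1}2$. By enlarging $C$ we may then assume $d\ge d_0$ and $\dim_H(E)>\frac{d-1}2$. Take $s<\dim_H(E)$ and $\tau$ as in the proposition. For $\nu$-a.e.\ $y$ we have $\sum_R\|P_RD^y_*\mu\|_{(\tau)}<\infty$. Hence $D^y_*\mu=f_1+f_2$ with $f_1\in L^1$ and $f_2\in H^{(\tau-1)/2}$. For $\tau=1$ this measure is absolutely continuous, which proves Theorem \ref{main}.

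Let $\tau<1$, and suppose that $\spt D^y_*\mu$ has dimension less than $\tau$. Cover it by finitely many intervals $J$ with $\sum|J|^\tau<\eps$. Let $g=\max_Jg_J$, where $0\le g_J\le1$ is a standard bump equal to $1$ on $J$. The double integral formula for the Sobolev norm gives
$\|g\|_{H^{(1-\tau)/2}}^2\lesssim\sum\|g_J\|^2_{H^{(1-\tau)/2}}\lesssim\eps$.
So $1\le\int_{\spt g}|f_1|+O(\eps^{1/2})$, which fails for small $\eps$. This proves Theorem \ref{dimension}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit} using Proposition \ref{est2}]
We remove heavy plates as in \cite[Section 4.4]{DORZ}, using the two results quoted at the start of Section \ref{s3}. Let $k=\lfloor d/2\rfloor+1$ and $s<t<\min(k,\dim_H(E))$, and take $t$-dimensional $\mu,\nu$ on $E$. If $\mu$ charges a $k$-plane, apply \cite{PS} in that plane, noting that $t>\frac{k+1}2$. Otherwise, by compactness, the largest $\mu$-mass of an $(r,k)$-plate tends to $0$ with $r$.

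Take $\eta$ from Lemma \ref{plates} and put $r_i=2^{-2^i}$. Let $A_i(y)$ be the union of the $(r_i,k)$-plates that contain $y$ and have $(\mu+\nu)$-mass at least $r_i^\eta$. Fix a large $i_0$. For $y$ in a set of positive $\nu$-measure, each $A_i(y)$ with $i\ge i_0$ lies in one $(r_{i-1},k)$-plate. According to the mass of that plate, either $A_i(y)\subset A_{i-1}(y)$ or $\mu(A_i(y))<r_{i-1}^\eta$. Therefore $\mu(\bigcup_{i\ge i_0}A_i(y))<\frac12$ for these $y$.

For each $l$ fix a dyadic grid of cubes with diameter in $(r_l/4,r_l/2]$. Let $X_i(y)$ be what remains of $\R^d$ after deleting, for $i_0\le l\le i$, the cubes of the $l$-th grid contained in $A_l(y)$. Fix a small $\kappa>0$. Given $R$, choose $i$ with $R^{-2\kappa}<r_i\le R^{-\kappa}$, and put $m_R^y=D^y_*(\mu|_{X_i(y)})$.

If $x\in X_i(y)$, then no $(r_i/2,k)$-plate of mass at least $R^{-\kappa\eta}$ contains both $x$ and $y$. Apply Theorem \ref{ren} with $r=r_i/2$, with $(\kappa\eta,\kappa)$ in place of $(\eta,\eps)$, and with each dyadic $\rho\in[R^{-1},R^{-3\kappa}]$. After deleting a negligible set from $\{(x,y):x\in X_i(y)\}$, we obtain a set $\cG$ as in Proposition \ref{est2}, provided $\kappa\ll\eps$. Apply that proposition with $\mu'$ equal to the restriction of $\mu$ to each of the $R^{O(\kappa)}$ cubes of the $i$-th grid. It follows that $\int\|P_Rm^y_R\|_{(1)}\,d\nu$ is negligible.

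The measures $m_R^y$ decrease with $R$, and
\[
\|P_{\le R}m_R^y-P_{\le R/2}m^y_{R/2}\|_{(1)}\lesssim\|P_Rm_R^y\|_{(1)}+(m^y_{R/2}-m^y_R)(\R).
\]
So $P_{\le R}m^y_R$ converges in $L^1+L^2$ for a.e.\ $y$. Its limit is the measure $\lim_R m_R^y$, which is supported on $D^y(E)$ and has mass at least $\frac12$ for a set of $y$ of positive measure.
\end{proof}

\section{Radial projections and rich tubes}\label{s3}

The first result below is \cite[Theorem 1.13]{Ren}, in a slightly weakened version of the form given in \cite[Theorem 3.1]{DORZ}. The second combines \cite[Lemmas 3.3 and 3.4]{DORZ}, which are also taken from \cite{Ren}.

\begin{theorem}\label{ren}
Let $1\le k\le n-1$, $k-1<\alpha\le k$ and $\eta,\eps>0$. There is $\gamma>0$, depending only on these parameters, such that the following holds. Let $\mu_1,\mu_2$ be $\alpha$-dimensional measures with $\sim1$-separated supports in the unit ball of $\R^n$, and let $\rho<r<1$. Let $A$ be the set of pairs lying in a common $(r,k)$-plate of $(\mu_1+\mu_2)$-mass at least $\rho^\eta$. Then there is a set $B$ with $\mu_1\times\mu_2(B)\lesssim\rho^\gamma$ such that
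\[
\mu_2(T\setminus(A_z\cup B_z))\lesssim\rho^{\alpha-\eps}/r
\]
for every $z\in\spt\mu_1$ and every $\rho$-tube $T$ through $z$.
\end{theorem}

\begin{lemma}\label{plates}
Let $k-1<t\le k\le d-1$ with $k$ a positive integer, and let $\mu,\nu$ be $t$-dimensional measures in $B(0,2)$. There is $\eta>0$ such that, for small $r$ and all $y$ outside a set of $\nu$-measure $r^\eta$, the $(r,k)$-plates $H\ni y$ with $(\mu+\nu)(H)\ge r^\eta$ all lie in one $(r^{1/2},k)$-plate.
\end{lemma}

Let $\alpha>0$, $j\ge1$ and $\delta=\delta(R)\in[R^{-1},1]$. We call a sequence of measures $\Theta$ of mass at most $1$ on $S^n$ \emph{$(\alpha,j)$-spread down to $\delta$} if
\begin{itemize}
\item[(i)] $\Theta(B(v,\rho))\lessapprox\rho^\alpha$ for all $v$ and all $\rho\ge\delta$;
\item[(ii)] in case $j\ge2$, the integer $k=\lceil\alpha\rceil+j-1$ is at most $n$, and $\sup_W\Theta(W^{(R^{-\kappa})})$ is negligible for every $\kappa>0$, where $W$ ranges over the $k$-dimensional linear subspaces.
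\end{itemize}
If $\delta$ is negligible and (i) holds with some exponent greater than $k-1$, then the bound in (ii) follows by covering $W\cap S^n$ with balls.

\begin{lemma}[Thin planes]\label{thin}
Let $\mu$ be a measure and $v$ a map into $S^n$ such that $\Theta=v_*\mu$ is $(\alpha,j)$-spread down to $\delta$. Let $\eps>0$ and $\rho=\rho(R)\in[\delta,1]$. Suppose that each tuple $(x_1,\dots,x_{j-1})$ is assigned at most $R^{-\eps}\rho^{-\alpha}$ subspaces of dimension at most $j$, each containing $v(x_1),\dots,v(x_{j-1})$. Then the set $\mathcal B$ of tuples $(x_1,\dots,x_j)$ for which $v(x_j)$ is within $\rho$ of an assigned subspace has negligible $\mu^j$-measure.
\end{lemma}

\begin{proof}
For $j=1$ this follows from (i). Let $j\ge2$.

\emph{Step 1.} We claim that for each $\eps'>0$ there is $G\subset S^n\times S^n$, whose complement is $\Theta\times\Theta$-negligible, such that $|u\wedge v|\ge R^{-\eps'}$ on $G$ and
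\begin{equation}\label{step1}
\Theta(G_u\cap P^{(r)})\lesssim R^{\eps'}r^\alpha
\end{equation}
for all $r\ge\delta$ and all two-dimensional subspaces $P\ni u$.

It suffices to treat one dyadic $r\le R^{-\eps'/\alpha}$. Fix $\kappa\ll\eps'$. By (ii) there is $0<\eta<\kappa/2$ such that the $R^{-\kappa/2}$-neighborhood of any subspace of dimension $\lceil\alpha\rceil+1$ has mass at most $R^{-2\eta}$. Let $\gamma\le1$ be given by Theorem \ref{ren} for $(\eta,\kappa)$, and fix $\sigma\ll\kappa\gamma$.

By (ii) we may discard the pairs with $|u\wedge v|<R^{-\sigma}$. Cover the others by $R^{O(\sigma)}$ products $U_1\times U_2$ of caps of radius $R^{-2\sigma}$. In each product discard the pairs with
\begin{equation}\label{heavy}
\Theta\big(U_2\cap\spn(u,v)^{(R^{2\sigma}r)}\big)>R^{\eps'/2}r^\alpha.
\end{equation}
The remaining pairs satisfy \eqref{step1}, so we need only show that \eqref{heavy} is rare.

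A projective map of distortion $R^{O(\sigma)}$ takes $U_1,U_2$ into two fixed separated balls inside the unit ball of $\R^n$. Push $\Theta|_{U_i}$ forward, average it at scale $\delta$, and multiply it by $R^{-C\sigma}$. Complete it to a probability measure $\mu_i$ by adding a multiple of Lebesgue measure on the $i$-th ball. Then $\mu_1,\mu_2$ are $\alpha$-dimensional with bounded constants, and every $(R^{-\kappa},\lceil\alpha\rceil)$-plate has mass less than $R^{-\eta}$.

Apply Theorem \ref{ren} with plates of thickness $R^{-\kappa}$ and tubes of radius $r'=R^{C\sigma}r$. The set $A$ is empty, so $\mu_2(T\setminus B_z)\lesssim R^{2\kappa+O(\sigma)}r^\alpha$. For each $z$, cover $\spt\mu_2$ by boundedly overlapping $r'$-tubes through $z$, chosen so that every much thinner tube through $z$ and $\spt\mu_2$ lies in one of them. The image of a pair satisfying \eqref{heavy}, even after a $\delta$-perturbation, lies in such a tube with $\mu_2(T)\ge R^{\eps'/2-O(\sigma)}r^\alpha$. At least half of this mass belongs to $B_z$. Hence all the pairs satisfying \eqref{heavy} have measure at most $R^{O(\sigma)}(r')^\gamma\le R^{O(\sigma)-\kappa\gamma}$. This proves the claim.

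\emph{Step 2.} Suppose that $\mu^j(\mathcal B)\gtrapprox1$ along a subsequence. Let $\eps'\to0$ so slowly that the complement of $G$ has measure at most $\mu^j(\mathcal B)/2j$. By Fubini we can fix $x_1$, with $u=v(x_1)$, such that the tuples $(x_2,\dots,x_j)\in\mathcal B_{x_1}$ with all $v(x_i)\in G_u$ have measure $\gtrapprox1$.

Restrict $\mu$ to $v^{-1}(G_u)$, and let $v'(x)$ be the normalized projection of $v(x)$ to $u^\perp$. By \eqref{step1} and (ii), the distribution of $v'$ is $(\alpha,j-1)$-spread on $S^{n-1}$. The projections of the assigned subspaces have dimension at most $j-1$ and contain $v'(x_2),\dots,v'(x_{j-1})$. For the tuples above, $v'(x_j)$ is within $R^{o(1)}\rho$ of one of them. This contradicts the lemma for $j-1$ and $\eps/2$.
\end{proof}

\begin{lemma}[Rich tubes]\label{rich}
In a fixed ball of $\R^{n+1}$, let $\mu$ be a measure of mass at most $1$ on $\{|z_{n+1}|\le\frac1{10}\}$, and let $Y\subset\{|z_{n+1}-1|\le\frac1{10}\}$ be finite. Suppose that $Y$ has diameter $\lesssim r_0/\delta$, has $O(1)$ points in each $r_0$-ball, and satisfies
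\[
\#(Y\cap B(z,r))\le K(r/r_0)^\alpha\qquad(r\ge r_0).
\]
For $y\in Y$ let $\mu_y\le\mu$ be a measure whose radial projection from $y$ is $(\alpha,j)$-spread down to $\delta$, uniformly in $y$. Let $\ell(x,y)$ be the line through $x$ and $y$. Then there is $C=C(n,\alpha)$ such that, for every $\eta>0$, the following quantity is negligible:
\[
\frac1{\#Y}\sum_{y\in Y}\mu_y\big\{x:\#\big(Y\cap\ell(x,y)^{(R^\eta r_0)}\big)>R^{C\eta}K^{1/j}\big\}.
\]
\end{lemma}

\begin{proof}
Put $M=R^{C\eta}K^{1/j}$, and call $(x,y)$ rich if it satisfies the inequality in braces. Suppose that the lemma fails. By H\"older's inequality, along a subsequence the tuples $(y,x_1,\dots,x_j)$ with all $(x_i,y)$ rich have measure $\gtrapprox1$ with respect to $\frac1{\#Y}\sum_y\delta_y\times\mu_y^j$. Write $v_i=\frac{x_i-y}{|x_i-y|}$ and $W_i=\spn(v_l:l\ne i)$. After removing a negligible set of tuples, we may assume:
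\begin{itemize}
\item[(a)] $|v_1\wedge\dots\wedge v_j|\ge R^{-\eta}$;
\item[(b)] for each $i$ and each dyadic $r$ with $R^{4\eta}r_0\le r\lesssim r_0/\delta$, there are at most $R^{(3\alpha+1)\eta}K$ points $y'\in Y\cap B(y,r)$ such that $v_i$ is within $R^\eta r_0/r$ of $W_i+\R(y'-y)$.
\end{itemize}
Property (a) follows from (ii). For (b), fix $i$, $r$, $y$ and the $x_l$ with $l\ne i$, and put $\rho=R^{3\eta}r_0/r$. Given (a), if $y'$ is counted for $v_i$, then the lines spanned by $v_i$ and $y'-y$ modulo $W_i$ make an angle $O(R^{-\eta}\rho)$. So a maximal $\rho$-separated family of lines modulo $W_i$ that come from vectors $v_i$ violating (b) has at most $R^{-(3\alpha+1)\eta}(r/r_0)^\alpha=R^{-\eta}\rho^{-\alpha}$ members. Lemma \ref{thin} now applies.

Since $\mu_y\le\mu$, we can fix $x_1,\dots,x_j$ so that the set $Y_0$ of those $y$ that complete a surviving tuple has $\#Y_0\gtrapprox\#Y$. Partition $Y$ into \emph{$i$-fibers} according to the direction of $y-x_i$, at resolution $r_0$. By richness, $Y_0$ meets at most $R^{O(\eta)}\#Y/M$ of these. Obtain $Y_i$ from $Y_{i-1}$ by deleting the $i$-fibers that contain fewer than $R^{-C_1\eta}M$ points of $Y_{i-1}$. For suitable $C_1=C_1(n)$ this deletes at most $R^{-\eta}\#Y$ points, so there is a point $y_j\in Y_j$.

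There are at least $(R^{-C_1\eta}M)^j$ chains $y_j,y_{j-1},\dots,y_0$ in which $y_{i-1}\in Y_{i-1}$ lies in the $i$-fiber of $y_i$. In any such chain $y_{i-1}=(1-t_i)y_i+t_ix_i+O(r_0)$ with $|t_i|\le\frac14$. Hence
\[
y_0-y_j=\sum_i t_i'(x_i-y_j)+O(r_0),\qquad t_i'=t_i\prod_{l<i}(1-t_l).
\]
By (a) at $y=y_j$, the endpoint $y_0$ determines the $t_i'$, and thus the whole chain, to within $O(R^\eta r_0)$. So there are at least $R^{-O(\eta)}M^j$ distinct endpoints.

On the other hand, if $|y_0-y_j|\sim r\ge R^{4\eta}r_0$, then some $|t'_i|\gtrsim r$, and $v_i$ is within $O(r_0/r)$ of $W_i+\R(y_0-y_j)$. By (b) there are at most $R^{O(\eta)}K$ endpoints in all. For large $C$ this is a contradiction.
\end{proof}

\section{Construction of good cutoffs}\label{s4}

Fix $\frac{d-1}2<s\le\frac{d+1}2$, and put
\[
\lambda=s-\tfrac{d-1}2\in(0,1],\qquad\rho_a=R^{-(1-a)/2}\quad(0\le a\le1).
\]
Let $\phi$ be an even smooth function, nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Throughout, $\eta>0$ is arbitrarily small.

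\subsection{Frames}
A \emph{frame} consists of orthonormal coordinates, widths $w_1,\dots,w_{d-1}\in[R^{-1/2},1]$, and measures $\nu$, $\mu$ and $\mu_y\le\mu$ of mass at most $1$. We require that $\nu(B(z,r))\lesssim r^s$, that $\mu$ is supported in
\[
\Omega=\{|x_i|\le4w_i\ (i<d),\ |x_d|\le\tfrac1{10}\},
\]
and that $\nu$ is supported in $\Omega+(0,\dots,0,1)$. Put $\zeta(x)=\phi(5x_d)\prod_{i<d}\phi(x_i/8w_i)$. We allow a family of frames for each $R$. All hypotheses and conclusions are then uniform over the family.

A \emph{cutoff of depth $a$} is a measurable family of functions $0\le\chi_y\le1$ with $|\partial^\beta\chi_y|\lesssim_\beta\rho_a^{-|\beta|}$ on $[-8,8]^{d-1}\times[-\frac15,\frac15]$. It then has every smaller depth as well. A \emph{layer of depth $a$} is a set $\{y:y_d\in J\}$, where $J$ is an interval of length at most $R^{-a}$. We write $f_y(x)=F_y(|x-y|^2)$, where the $F_y\in L^2(\R)$ are arbitrary functions with Fourier support in $R/2\le|\omega|\le2R$.

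Let $U(a)$ be the infimum of the numbers $U\ge0$ with the following property. For every $\nu'\le\nu$ supported in a layer of depth $a$, there is a cutoff of depth $a$ such that
\begin{gather}
\iint(1-\chi_y)\,d\mu_y\,d\nu'(y)\lesssim R^{-\gamma}\nu'(\R^d),\label{U1}\\
\int\zeta\Big|\int\chi_yf_y\,d\nu'(y)\Big|^2dx\lesssim R^{U-s}\int\|F_y\|_2^2\,d\nu'(y)\quad\text{for all }(F_y).\label{U2}
\end{gather}
Here $\gamma>0$ and all constants must be independent of $R$ and $\nu'$. Increasing the widths increases $\zeta$, so it cannot decrease $U(a)$.

\begin{lemma}\label{dual}
Suppose that \eqref{U2} holds for $\nu'=\nu$ and a cutoff of depth $0$. If $\mu'\le\mu$ and $\mu'(B(x,r))\lesssim r^t$, then
\[
\int\|P_RD^y_*(\chi_y\mu')\|_2^2\,d\nu(y)\lesssim R^{d-t-s+U}.
\]
The same holds with $\zeta$ replaced by any function with values in $[0,1]$ that equals $1$ on $\spt\mu$, is supported in $B(0,\frac1{10})$, and is smooth at scale $R^{-1/2}$.
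\end{lemma}

\begin{proof}
Let $g=\zeta\int\chi_yf_y\,d\nu$. Integration by parts shows that $\widehat g$ decays rapidly outside $B(0,CR)$. Also $\int_{B(0,CR)}|\widehat{\mu'}|^2\lesssim R^{d-t}$. Hence $|\int g\,d\mu'|^2\lesssim R^{d-t}R^{U-s}\int\|F_y\|_2^2\,d\nu$, which is the dual form of the claim.
\end{proof}

\subsection{Orthogonality}
For $i<d$ put $\theta_i(x,y)=\frac{x_i-y_i}{x_d-y_d}$, which is $O(w_i)$ on $\spt\zeta\times\spt\nu$. The displacement of $y'$ from the line $\ell(x,y)$ is measured by
\begin{align*}
E_i(x;y,y')&=(y_i-y_i')-\theta_i(x,y)(y_d-y_d')\\
&=(x_d-y_d')\big(\theta_i(x,y')-\theta_i(x,y)\big).
\end{align*}

\begin{lemma}\label{osc}
Let $y,y'\in\spt\nu$, $i<d$ and $0<r\le1$. Let $A$ be supported in $\spt\zeta$, with $|\partial_i^k\partial_d^lA|\lesssim r^{-k-l}$ for all $k,l$. Suppose that
$|E_i|\gtrsim R^{\eta-1}r^{-1}+r|y_d-y_d'|$ on $\spt A$. Then
\[
\int Af_y\overline{f_{y'}}\,dx=\RapDec(R)\|F_y\|_2\|F_{y'}\|_2.
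\]
\end{lemma}

\begin{proof}
The vector field $L=\partial_i-\theta_i(x,y)\partial_d$ annihilates $f_y$, and $L|x-y'|^2=2E_i$. For $k\ge1$ we have $|L^kE_i|\lesssim|y_d-y_d'|\lesssim|E_i|/r$. Expand $F_{y'}$ by Fourier inversion and integrate by parts along $L$. Each integration gains a factor $(Rr|E_i|)^{-1}\lesssim R^{-\eta}$.
\end{proof}

A \emph{box of depth $p$} is a dyadic box whose sides are
\[
l_i(p)=\max\big(w_iR^{-p},(Rw_i)^{-1}\big)\quad(i<d),\qquad l_d(p)=R^{-p},
\]
rounded down to powers of $2$. The first term in the maximum is the larger one exactly when $w_i\ge\rho_p$. Lemma \ref{osc} with $r=\min(w_i,\rho_p)$ gives the following.
\begin{itemize}
\item[(S)] Let $\chi$ have depth $p$. If $|y_d-y'_d|\lesssim R^{-p}$ and $|y_i-y_i'|\ge R^\eta l_i(p)$ for some $i<d$, then $\int\zeta\chi_y\chi_{y'}f_y\overline{f_{y'}}=\RapDec(R)\|F_y\|_2\|F_{y'}\|_2$.
\end{itemize}
The change of variables $x\mapsto(\theta(x,y),|x-y|^2)$ has Jacobian $\sim1$. So if $Z\subset\spt\zeta$ and each $\theta_i(\cdot,y)$ varies by at most $r_i$ on $Z$, then
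\begin{equation}\label{polar}
\int_Z|f_y|^2\lesssim r_1\cdots r_{d-1}\|F_y\|_2^2.
\end{equation}

We record two simple bounds:
\begin{equation}\label{trivial}
U(1)=0,\qquad U(a)\le b-a+U(b)\quad(a\le b).
\end{equation}
For the first, take $\chi=1$ and use (S), \eqref{polar} with $r_i\sim w_i$, and Schur's test; a box of depth $1$ has $\nu$-mass $\lesssim R^{-s}\prod w_i^{-1}$. For the second, cut the layer into $O(R^{b-a})$ layers of depth $b$ and use Cauchy--Schwarz.

\subsection{Profiles and routes}
We say that a frame has \emph{rank $n$ on $[a_0,a_*]$} if $w_i\ge\rho_{a_*}$ for $i\le n$ and $w_i\le\rho_{a_0}$ for $n<i<d$. In this range of depths the boxes are not subdivided in the coordinates $n<i<d$. Put
\[
N(z)=(z_1/w_1,\dots,z_n/w_n,z_d).
\]
The pair $(\alpha,j)$ is \emph{available} if the radial projection of $N_*\mu_y$ from $N(y)$ is $(\alpha,j)$-spread down to $R^{-(a_*-a_0)/2}$, uniformly in $y$.

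Let $a\in[a_0,a_*]$. A \emph{profile} is a function $h$ on $[a,a_*]$ such that $h(p)\ge\lambda p$ and $h(p)+np/2$ is nondecreasing and $d$-Lipschitz. A \emph{step} is an interval $[u,v]\subset[a,a_*]$ with $2v-u\le a_*$. Its \emph{cost} may be taken to be $v-u$, or
\begin{equation}\label{cost}
\frac1j\max_{u\le p\le v}\Big(h(v)-h(p)+\big(\tfrac n2-\alpha\big)(v-p)\Big)
\end{equation}
for any available $(\alpha,j)$. A \emph{route} is a sequence $a=u_0\le\dots\le u_M\le b\le a_*$ in which each $[u_{l-1},u_l]$ is a step. If the steps have total cost $c$, the \emph{value} of the route is
\[
c+\max\Big(U(b),\ \lambda-\min_{[u_M,b]}h\Big),
\]
where the second entry is omitted if $u_M=b$.

\begin{prop}\label{route}
If every profile on $[a,a_*]$ has a route of value at most $W$, then $U(a)\le W$.
\end{prop}

\begin{proof}
The value of a route is continuous in $h$ and does not increase when a positive constant is added to $h$. By Arzel\`a--Ascoli, finitely many routes serve all profiles with value at most $W+\eta$. The constants below are therefore uniform.

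\emph{Regularization.} Let $\nu'$ be given. Take a grid of depths with mesh $(\log R)^{-1/2}$, and pigeonhole the masses of boxes from the finest depth to the coarsest, as in \cite{KS}. This extracts a fraction $R^{-o(1)}$ of the measure on which every box of depth $p$ has mass $0$ or $R^{-m(p)+o(1)}$, with $m$ nondecreasing and $d$-Lipschitz. Repeat until at most a fraction $R^{-\eta}$ is left, and put $\chi_y=0$ there. At the price of a factor $R^{O(\eta)}$, we may assume that $\nu'$ is a single regular piece. We ignore boxes of mass zero from now on. Define $h$ by
\begin{equation}\label{defh}
R^{-m(p)}\rho_p^{\,n}\prod_{n<i<d}w_i=R^{-\frac{d-1}2-h(p)}.
\end{equation}
Covering a box by $R^{-p}$-balls gives $R^{-m(p)}\lessapprox R^{-sp}\prod_{n<i<d}\max(1,\rho_p^2/w_i)$. For these $i$ we have $\max(w_i,\rho_p^2)\le\rho_p$, so the left side of \eqref{defh} is $\lessapprox R^{-sp}\rho_p^{d-1}$. After adding $o(1)$, the function $h$ is thus a profile. Fix its route.

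For each box $Q$ of depth $u_l$ we shall construct a cutoff of depth $u_l$ that satisfies \eqref{U1} for $\nu'|_Q$, and we shall estimate $G_Q=\int_Q\chi_yf_y\,d\nu'$. We proceed from $l=M$ down to $l=0$.

\emph{The interval $[u_M,b]$.} Let $Q$ have depth $u_M$. Cut it into dyadic layers of depth $b$, and on each layer use the cutoff provided by the definition of $U(b)$. Expand $\int\zeta|G_Q|^2$. By Cauchy--Schwarz, equal or adjacent layers contribute $\lesssim R^{U(b)+\eta-s}\int_Q\|F_y\|_2^2\,d\nu'$. If $u_M=b$ there is nothing else.

Any other pair $y,y'$ has $|y_d-y_d'|\sim R^{-p}$ with $p\in[u_M,b]$. By (S) we may assume $|y_i-y'_i|\le R^\eta l_i(p)$ for all $i<d$. Lemma \ref{osc} with $r=\rho_p$ lets us insert into the integral, one at a time, the factors $\phi(E_i/R^{\eta-p}\rho_p)$ for $i\le n$. On their common support, $\theta_i(\cdot,y)$ and $\theta_i(\cdot,y')$ vary by $O(R^\eta\rho_p)$ for $i\le n$. So \eqref{polar} gives
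\[
\Big|\int\zeta\chi_y\chi_{y'}f_y\overline{f_{y'}}\Big|\lesssim R^{O(\eta)}\rho_p^{\,n}\Big(\prod_{n<i<d}w_i\Big)\|F_y\|_2\|F_{y'}\|_2.
\]
For fixed $y$ and dyadic $R^{-p}$, the relevant $y'$ have mass at most $R^{O(\eta)-m(p)}$. By Schur's test and \eqref{defh}, these pairs contribute at most
\[
R^{O(\eta)-s+\lambda-\min_{[u_M,b]}h}\int_Q\|F_y\|_2^2\,d\nu'.
\]

\emph{A step $[u,v]$ of cost $c$.} Put $\delta=R^{u-v}$. The condition $2v-u\le a_*$ gives
\begin{equation}\label{smooth}
w_i\delta\ge\rho_u\qquad(i\le n).
\end{equation}
Let $Q$ have depth $u$, and suppose that cutoffs have been constructed on the boxes $q\subset Q$ of depth $v$. Choose $z_q\in q\cap\spt\nu'$ and let
\[
k_q(x,A)=\#\{q'\subset Q:|E_i(x;z_q,z_{q'})|\le Aw_iR^{-v}\text{ for all }i\le n\}.
\]
This depends on $x$ only through $\vartheta=(\theta_i(x,z_q)/w_i)_{i\le n}$. Moving $\vartheta$ by $\delta$ changes $E_i$ by at most $w_iR^{-v}$. Mollifying an indicator function of $\vartheta$ at scale $\delta$, we obtain $0\le\psi_q\le1$ such that
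\begin{align*}
k_q(x,3R^\eta)\le R^{c+C\eta}\ &\Longrightarrow\ \psi_q(x)=1,\\
\psi_q(x)\ne0\ &\Longrightarrow\ k_q(x,2R^\eta)\le R^{c+C\eta}.
\end{align*}
For $y\in q$ multiply $\chi_y$ by $\psi_q$, so that $G_Q=\sum_q\psi_qG_q$. By \eqref{smooth} the new cutoff has depth $u$.

We check that \eqref{U1} persists when $C$ is large. If $c=v-u$, then $\psi_q=1$, because a tube meets only $R^{O(\eta)}$ boxes in each layer. Suppose that $c$ is given by \eqref{cost}. Choose $y_q\in q\cap\spt\nu'$ at which $\int(1-\psi_q)\,d\mu_y$ is at least its $\nu'$-average over $q$. The set $Y=\{N(y_q)\}$ has $\lessapprox R^{m(v)-m(p)}$ points in any ball of radius $R^{-p}$, for $u\le p\le v$. It therefore satisfies the hypotheses of Lemma \ref{rich} with $r_0=R^{-v}$ and $K=R^{jc+o(1)}$. If $\psi_q(x)\neq1$, then more than $R^{c+C\eta}$ points of $Y$ lie within $O(R^{\eta}r_0)$ of $\ell(N(x),N(y_q))$. The boxes $q$ have equal masses up to a factor $R^{o(1)}$, so Lemma \ref{rich} gives \eqref{U1}.

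Next, for $y\in q$ and $y'\in q'$ we have $E_i(x;y,y')=E_i(x;z_q,z_{q'})+O(w_iR^{-v})$ when $i\le n$. By \eqref{smooth} and Lemma \ref{osc} with $r=\rho_u$, we may insert the factors
\[
\phi\big(E_i(x;z_q,z_{q'})/w_iR^{\eta-v}\big),\qquad i\le n,
\]
into $\int\zeta\psi_q\psi_{q'}G_q\overline{G_{q'}}$. Interchanging $z_q$ and $z_{q'}$ changes $|E_i|$ by a factor less than $2$. So on the support of these factors, $q'$ is counted in $k_q(x,2R^\eta)$ and $q$ is counted in $k_{q'}(x,2R^\eta)$. Using $2|G_q||G_{q'}|\le|G_q|^2+|G_{q'}|^2$, we obtain
\[
\int\zeta|G_Q|^2\le R^{c+C\eta}\sum_{q\subset Q}\int\zeta|G_q|^2+\RapDec(R)\int_Q\|F_y\|_2^2\,d\nu'.
\]

Finally, by (S), summing over the boxes of depth $a$ in the given layer loses only $R^{O(\eta)}$. Altogether $U(a)\le W+O(\eta)$, where the constant depends on the number of steps. Since the finite set of routes may be fixed first and the parameter $\eta$ in the rest of the proof then sent to zero, $U(a)\le W$.
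\end{proof}

\section{Minimal convex hulls and Proposition \ref{est1}}\label{s5}

\begin{lemma}\label{block}
Suppose that a frame has rank $n$ on $[a_0,a_*]$, and that $(\alpha,j)$ is available with $\alpha\ge\frac n2-1$. Then for $a\in[a_0,a_*]$,
\[
U(a)\le\frac{2(1-a)}j+U\Big(\frac{a+a_*}2\Big).
\]
\end{lemma}

\begin{proof}
Let $b=\frac{a+a_*}2$ and let $h$ be a profile. Let $u$ be the last point of $[a,b]$ with $h(u)\le\lambda$, or $u=a$ if there is none. The step $[a,u]$ costs at most $(\lambda-\lambda a+b-a)/j\le2(1-a)/j$. If $u<b$, then $h\ge\lambda$ on $[u,b]$. Apply Proposition \ref{route} to the route $a\le u\le b$.
\end{proof}

\subsection{A minimal counterexample}
For a Borel set $X\subset\spt\mu$ put
\[
I(X)=\int\|P_RD^y_*(\mu|_X)\|_{(\tau)}\,d\nu(y),\qquad\vol(X)=\big|(\operatorname{conv}X)^{(R^{-1/2})}\big|.
\]
The functional $I$ is subadditive on disjoint sets. Call a sequence of sets $X=X_R$, defined for infinitely many $R$, \emph{bad} if $I(X)\gtrapprox1$. Suppose that Proposition \ref{est1} fails, so that bad sequences exist. Let $v_*\le\frac d2$ be the supremum of $\limsup(-\log_R\vol(X))$ over all of them. A diagonal argument produces a bad sequence with $\vol(X)=R^{-v_*+o(1)}$.

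By the definition of $v_*$, for every $\kappa>0$ there is $\gamma(\kappa)>0$ such that, for large $R$,
\[
X'\subset X,\quad\vol(X')\le R^{-\kappa}\vol(X)\quad\Longrightarrow\quad I(X')\le R^{-2\gamma(\kappa)}.
\]
Remove from $X$ disjoint sets $X'$ of this kind with $\mu(X')\ge R^{-\gamma(\kappa)}$, for as long as possible. The values of $I$ on the removed sets add up to at most $R^{-\gamma(\kappa)}$. Do this for $\kappa=1,\frac12,\dots,\frac1{i(R)}$, where $i(R)\to\infty$ so slowly that the remaining set $X^*$ has $I(X^*)\ge I(X)/2$. Write $\mu^*=\mu|_{X^*}$.

By John's theorem there is an ellipsoid $B\supset(\operatorname{conv}X)^{(R^{-1/2})}$ with $|B|\sim\vol(X)$ and with semiaxes at most $\frac1{200}$. Move the origin to its center. Our construction has the following consequence.
\begin{itemize}
\item[(N)] Fix $\kappa>0$. If $B$ has width $w\ge R^{\kappa-1/2}$ in some direction, then every slab of thickness $O(R^{-\kappa}w)$ normal to that direction has negligible $\mu^*$-mass, uniformly.
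\end{itemize}
Indeed, the part of $X^*$ in such a slab has $\vol\lesssim R^{-\kappa}|B|$. We will show that $I(X^*)$ is negligible, which is a contradiction.

\subsection{Grouping the pins}
Choose a maximal family of points $z\in\spt\nu$ for which the sets $[\frac12,2]z+B$ are disjoint. Partition $\nu=\sum_z\nu_z$, with $\nu_z$ supported in $[\frac14,4]z+4B$. Let $\zeta_B$ be a standard bump equal to $1$ on $B$ and supported in $2B$. Suppose that the functions $\chi_y$ are smooth at scale $R^{-1/2}$ on $2B$, and put $G_z=\int\chi_yf_y\,d\nu_z$. We claim that
\begin{equation}\label{cells}
\int\zeta_B\Big|\sum_zG_z\Big|^2\lesssim R^{O(\eta)}\sum_z\int\zeta_B|G_z|^2+\RapDec(R)\int\|F_y\|_2^2\,d\nu.
\end{equation}

Expand $F_y$ and $F_{y'}$ by Fourier inversion. By nonstationary phase, the term involving $z$ and $z'$ decays rapidly unless
\[
|\omega(x-y)-\omega'(x-y')|\le R^{1/2+\eta}
\]
for some $x\in2B$, $y\in\spt\nu_z$, $y'\in\spt\nu_{z'}$ and $|\omega|\sim|\omega'|\sim R$. Since $B\supset B(0,R^{-1/2})$, this forces $z'\in tz+CR^\eta B$ with $|t|\sim1$. Then each of the bodies $[-1,1]z+B$ and $[-1,1]z'+B$ lies in the $O(R^\eta)$-dilate of the other. The sets $[\frac12,2]z'+B$ are disjoint, so a comparison of volumes leaves only $R^{O(\eta)}$ choices of $z'$ for each $z$. This proves \eqref{cells}.

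\subsection{Two frames}
Fix $z$. Take the $x_d$-axis along $z$. Take the other axes along the principal axes of the orthogonal projection of $B$ to $z^\perp$, with semiaxes $\beta_1\ge\dots\ge\beta_{d-1}\ge R^{-1/2}$. Put
\[
k=\lfloor2d/3\rfloor,\qquad j=\lfloor d/7\rfloor,\qquad\alpha=\tfrac{d-3}2<s-1.
\]
Choose $a_1\in\{0,\frac1d,\dots,\frac{d-1}d\}$ such that $\rho_{a_1}\le\beta_k<\rho_{a_2}$, where $a_2=a_1+\frac1d$. We treat the points $z$ with a given $a_1$ as one family. With the measures $\nu_z$ and $\mu_y=\mu^*$, consider two frames.
\begin{itemize}
\item Frame I has $w_i=\max(\beta_i,\rho_{a_1})$. It has rank $d-1$ on $[0,a_1]$.
\item Frame II is obtained from Frame I by increasing $w_1,\dots,w_k$ to $1$. It has rank $k$ on $[a_2,1]$.
\end{itemize}
The corresponding functions satisfy $U_{\rm I}\le U_{\rm II}$.

In Frame I, the points $x\in\Omega$ for which the direction of $N(x)-N(y)$ lies in a given $\rho$-ball belong to a Euclidean $O(\rho)$-tube. They therefore have mass $\lesssim\rho^{s-1}\le\rho^\alpha$. The same holds in Frame II for $\rho\ge\rho_{a_2}$, since there $|\theta_i|\lesssim\rho_{a_2}$ for $i>k$. For large $d$ we have $\lceil k/2\rceil+j-2<\alpha$. Hence $(k/2,j)$ is available in Frame II if $a_2<1$.

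We claim that $(\alpha,j)$ is available in Frame I if $a_1>0$. For large $d$ we have $\lceil\alpha\rceil+j-1\le k$. A subspace $W$ of dimension at most $k$ is annihilated by a unit vector $\xi$ supported in the coordinates $1,\dots,k,d$. Let
\[
\Lambda(x)=\xi\cdot N(x)=\sum_{i\le k}\xi_ix_i/\beta_i+\xi_dx_d,\qquad A=\max_B|\Lambda|.
\]
If the direction of $N(x)-N(y)$ is within $R^{-\kappa}$ of $W$, then
\begin{equation}\label{slab}
|\Lambda(x)-\Lambda(y)|\lesssim R^{-\kappa}.
\end{equation}
By the choice of axes, $|(\xi_1,\dots,\xi_k)|\le A+\frac1{200}$. If $A\le\frac1{100}$, then $|\xi_d|\ge\frac9{10}$ and $|\Lambda(y)|\ge\frac14|z||\xi_d|-4A\ge\frac1{10}$, so no $x\in B$ satisfies \eqref{slab}. If $A>\frac1{100}$, then the width of $B$ in the direction of $\nabla\Lambda$ is
\[
w=2A/|\nabla\Lambda|\gtrsim\beta_k\ge R^{\frac1{2d}-\frac12},
\]
and \eqref{slab} defines a slab of thickness $O(R^{-\kappa}w)$. We may assume $\kappa<\frac1{2d}$, and the claim follows from (N).

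\subsection{Conclusion}
Iterate Lemma \ref{block} in Frame II, starting at $a_2$. The quantity $1-a$ is halved each time, and $U_{\rm II}(a)\le1-a$ by \eqref{trivial}. So $U_{\rm II}(a_2)\le4/j$.

In Frame I, apply Lemma \ref{block} $\lceil\log_2d\rceil$ times, starting at $0$; omit this if $a_1=0$. We arrive within $\frac1d$ of $a_1$, and we pass to $a_2$ by \eqref{trivial}. Thus
\[
U_{\rm I}(0)\le\frac{2\lceil\log_2d\rceil}j+\frac2d+\frac4j\le C_0\frac{\log d}d
\]
with $C_0$ absolute.

Use the resulting cutoff on each $\nu_z$, and note that $\zeta_B\le\zeta$ in each frame. By \eqref{cells} and Lemma \ref{dual},
\[
\int\|P_RD^y_*(\chi_y\mu^*)\|_2^2\,d\nu\lesssim R^{d-2s+C_0\frac{\log d}d+O(\eta)}.
\]
For small $\eta$ the exponent is less than $1-\tau$. By \eqref{U1}, $\int\|P_RD^y_*((1-\chi_y)\mu^*)\|_1\,d\nu$ is negligible. Hence $I(X^*)$ is negligible. This contradiction proves Proposition \ref{est1}.\qed

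\section{Choice of routes and Proposition \ref{est2}}\label{s6}

Let $s=\frac d2+c_d$ and $V=2c_d$, so that $\lambda=\frac{1+V}2$. If Proposition \ref{est2} fails, then a diagonal argument gives a sequence of counterexamples $\cG$ with $R\to\infty$ and $\eps\to0$. Take the frame with all $w_i=1$ and $\mu_y=\mu|_{\cG_y}$. It has rank $d-1$ on $[0,1]$. The pair $(s,1)$ is available. Since $s>\lfloor d/2\rfloor$ and $\lfloor d/2\rfloor+1\le d-1$, so is $(\lfloor d/2\rfloor,2)$.

We will show that $U(0)\le V$. Since $d-t-s+V=s-t<0$, estimate \eqref{U1} and Lemma \ref{dual} then give the conclusion of the proposition along our sequence with a fixed positive exponent. This is a contradiction.

\begin{lemma}\label{comb}
Every profile on $[0,1]$ has a route with $b\ge\frac12$ and total cost $c\le Vb$ such that either $u_M=b$ or $c+\lambda-\min_{[u_M,b]}h\le V$.
\end{lemma}

Assume this for the moment. For a profile $h$ on $[a,1]$ with $a<1$, apply the lemma to the profile
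\[
p\mapsto\frac{h(a+(1-a)p)-\lambda a}{1-a}.
\]
On returning to $[a,1]$, the costs and $\lambda-h$ are multiplied by $1-a$. Put $\mathcal E(a)=\sup_{b\ge a}(U(b)-V(1-b))_+$. Proposition \ref{route} gives $\mathcal E(a)\le\mathcal E(\frac{1+a}2)$, while $\mathcal E(a)\le1-a$ by \eqref{trivial}. So $\mathcal E(0)=0$, as required.

\begin{proof}[Proof of Lemma \ref{comb}]
Define
\[
\begin{array}{llll}
g(p)=h(p)-\lambda p,&\sigma=\frac12,&H=1-V&(d\text{ odd}),\\[3pt]
g(p)=\frac12\big(h(p)-\frac p2\big),&\sigma=\frac25,&H=\frac56(1-V)&(d\text{ even}),
\end{array}
\]
and put $b_*=\sigma H/V$. Then $\sigma H+\lambda-H=V$. The constants $c_d$ are chosen so that $b_*=\frac1{2-V}<\frac34$ for $d\ge4$, and $b_*=\frac34$ for $d=3$.

We have $g\ge0$, and by \eqref{cost} a step $[u,v]$ costs at most $g(v)-\min_{[u,v]}g$. Moreover, a step $[0,u]$ with $h(u)\le H$ costs at most $\sigma H$. For odd $d$ this is \eqref{cost} with $j=2$. For even $d$ it holds because $\min(u,\frac H2-\frac u4)\le\frac25H$.

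Let $p_0$ minimize $h$ on $[\frac12,b_*]$. Suppose first that $h(p_0)\ge H$. Let $u$ be the last point of $[0,\frac12]$ with $h(u)\le H$, or $u=0$ if there is none. Then $h\ge H$ on $[u,b_*]$, and the route $0\le u\le b_*$ works.

Suppose from now on that $h(p_0)<H$. Note that $p_0$ minimizes $g$ on $[\frac12,p_0]$. We use the following observation.
\begin{itemize}
\item[($*$)] If $v\in[\frac12,\frac34]$ minimizes $g$ on $[\frac12,v]$, then $v$ can be reached from $0$ in two steps of total cost at most $\max(2v-1,g(v))$.
\end{itemize}
Indeed, if $v$ also minimizes $g$ on $[2v-1,v]$, pass through $2v-1$; the steps cost at most $2v-1$ and $0$. Otherwise that minimum is attained at some $u\in[2v-1,\frac12]$. Pass through $u$; the steps cost at most $g(u)$ and $g(v)-g(u)$.

Let $d\ge4$. Since $p_0\le\frac1{2-V}$, we have $2p_0-1\le Vp_0$. We also have $g(p_0)\le Vp_0$. This follows from $h(p_0)<H$ and $p_0\ge\frac12$, because $H<0.57<\frac{\lambda+V}2$ for odd $d$ and $H<0.54<V+\frac14$ for even $d$. So ($*$) gives a suitable route with $u_M=b=p_0$.

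Let $d=3$, so that $V=0.4$, $\lambda=0.7$ and $H=0.6$. Put $v_0=\frac{1+Vp_0}2$.

If $p_0>v_0$, let $v$ minimize $g$ on $[\frac12,v_0]$. Since $h(p)+p$ is nondecreasing,
\[
g(v)\le g(v_0)\le H+p_0-v_0-\lambda v_0=0.66p_0-0.25\le Vp_0.
\]
By ($*$) we reach $v$ at cost at most $Vp_0$. The further step $[v,p_0]$ costs nothing, and we take $u_M=b=p_0$.

If $p_0\le v_0$, then by ($*$) we reach $p_0$ at cost $c\le\max(Vp_0,g(p_0))$. If $c\le Vp_0$, take $b=p_0$. Otherwise $c\le g(p_0)<0.25<Vb_*$ and
\[
c+\lambda-h(p_0)\le\lambda(1-p_0)\le0.35<V,
\]
so we may take $u_M=p_0$ and $b=b_*$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BOZ} P. Bright, A. Ortiz, D. Zakharov, \emph{A continuum Beck-type theorem for hyperplanes}, arXiv:2510.10907.
\bibitem{BIY} W. Burstein, A. Iosevich, A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.
\bibitem{Ch} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), no. 19.
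\bibitem{CS} M. Cs\"ornyei, D. M. Stull, \emph{Hyperplane incidences and distance sets in higher dimensions}, arXiv:2609.38742.
\bibitem{DORZ} X. Du, Y. Ou, K. Ren, R. Zhang, \emph{New improvement to Falconer distance set problem in higher dimensions}, arXiv:2309.04103.
\bibitem{Fa} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika 32 (1985).
\bibitem{GLW} S. Gan, B. Liu, S. Wu, \emph{Lebesgue measure of distance sets and $L^2$ ball inflation}, arXiv:2610.05015.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu, F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.
\bibitem{Ka} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).
\bibitem{KS} T. Keleti, P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019).
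\bibitem{Liu19} B. Liu, \emph{An $L^2$-identity and pinned distance problem}, Geom. Funct. Anal. 29 (2019).
\bibitem{Liu26} B. Liu, \emph{Lebesgue measure of distance sets with regular pins and multi-scale Mizohata--Takeuchi-type estimates}, arXiv:2603.15328.
\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), github.com/openai/math.
\bibitem{PS} Y. Peres, W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000).
\bibitem{Ren} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.
\bibitem{SW} P. Shmerkin, H. Wang, \emph{On the distance sets spanned by sets of dimension $d/2$ in $\R^d$}, arXiv:2112.09044.
\bibitem{WZ} H. Wang, J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.
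\end{thebibliography}

\end{document}
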